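\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\LL}{\mathbb L}
\newcommand{\mO}{\mathcal O}\newcommand{\mG}{\mathcal G}\newcommand{\fm}{\mathfrak m}
\newcommand{\Prism}{{\mathbf\Delta}}\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\et}{\textup{\'et}}
\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\spec}{Spec}\DeclareMathOperator{\spa}{Spa}

\newtheorem{mainthm}{Theorem}
\newtheorem{maindef}[mainthm]{Definition}
\newtheorem{theorem}{Theorem}[section]
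\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mainrmk}[mainthm]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\title{Logarithmic prismatic cohomology without semistable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth proper variety of dimension $d$ over a complete algebraically closed extension of $\Q_p$, with $p>(d+1)!$. We show that derived logarithmic prismatic cohomology, sheafified on the adic space of $X$, gives a perfect complex of $\Ainf$-modules. It satisfies the Hodge--Tate, de Rham and \'etale comparisons and Poincar\'e duality, and it recovers the cohomology of any strictly semistable model. Nothing is assumed about the reduction of $X$.
\end{abstract}

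\maketitle
\tableofcontents

\section{Introduction}

Integral $p$-adic Hodge theory attaches a perfect complex of $\Ainf$-modules to a smooth proper variety $X$ over a $p$-adic field, provided that $X$ comes with a good model. The model is smooth in \cite{BMS,BS}, semistable in \cite{CK}, and log smooth in the work of Koshikawa and Yao \cite{Ko,KY}. Whether such models always exist is a long-standing problem. In this article we construct the complex from $X$ alone, whatever its reduction, as soon as $p$ is large compared with the dimension.

Let us describe the construction. Fix a complete algebraically closed nonarchimedean extension $C$ of $\Q_p$, with residue field $k$. Let $(\Ainf,(\xi))$ be the perfect prism attached to $\mO_C$, with the trivial pre-log structure. For a pre-log $\mO_C$-algebra $(B,P)$, let $\Prism_{(B,P)}$ be its derived log prismatic cohomology over $\Ainf$ \cite[Section 4]{KY}.

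\begin{maindef}\label{def:main}
Let $X$ be a smooth proper variety over $C$, and let $X^{\ad}$ be the topological space of its adic space. Let $\mO$ and $\Omega^i$ be the inverse images on $X^{\ad}$ of the Zariski sheaves $\mO_X$ and $\Omega^i_{X/C}$. Let $\mO^+\subset\mO$ be the sheaf of functions bounded by $1$, and put $M=\mO^+\cap\mO^\times$. Let $\Omega^i_+\subset\Omega^i$ be the $\mO^+$-submodule generated by the forms $\dlog f_1\wedge\dots\wedge\dlog f_i$ with $f_j\in\mO^\times$.
\begin{enumerate}
\item Let $\Prism_X$ be the $(p,\xi)$-completed sheafification of $U\mapsto\Prism_{(\mO^+(U),M(U))}$. Put $R\Gamma_\Prism(X)=R\Gamma(X^{\ad},\Prism_X)$.
\item The integral Hodge cohomology of $X$ is the homotopy fiber product
\[
\Hdg^i(X)=R\Gamma(X,\Omega^i_{X/C})\times_{R\Gamma(X^{\ad},\Omega^i)}R\Gamma(X^{\ad},\Omega^i_+).
\]
Put $\Hdg(X)=\bigoplus_i\Hdg^i(X)$. The same formula with de Rham complexes defines $R\Gamma^+_{\mathrm{dR}}(X)$.
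\end{enumerate}
\end{maindef}

These objects are functorial for all morphisms of varieties. After inverting $p$, the complexes in (2) become the usual Hodge and de Rham cohomology. Our main result is the following.

\begin{mainthm}\label{thm:main}
Let $X$ be a smooth proper variety of dimension $d$ over $C$, and assume that $p>(d+1)!$. Then $R\Gamma_\Prism(X)$ is a perfect complex of $\Ainf$-modules, with the following properties.
\begin{enumerate}
\item Hodge--Tate comparison: $R\Gamma_\Prism(X)/\xi$ has a finite multiplicative filtration with graded pieces $\Hdg^i(X)\{-i\}[-i]$, for $0\le i\le d$.
\item de Rham comparison: $R\Gamma_\Prism(X)\otimes^{\LL}_{\Ainf,\phi}\mO_C\cong R\Gamma^+_{\mathrm{dR}}(X)$.
\item The Frobenius $\phi^*R\Gamma_\Prism(X)\to R\Gamma_\Prism(X)$ is invertible away from $\xi$.
\item \'Etale comparison: $R\Gamma_{\et}(X,\Z/p^n)\cong(R\Gamma_\Prism(X)[1/\xi]/p^n)^{\phi=1}$, and
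\[
R\Gamma_{\et}(X,\Z_p)\otimes^{\LL}_{\Z_p}W(C^\flat)\cong R\Gamma_\Prism(X)\otimes^{\LL}_{\Ainf}W(C^\flat).
\]
\item If $X$ has a proper strictly semistable model over $\mO_C$, then $R\Gamma_\Prism(X)$ is the log prismatic cohomology of that model.
\item Poincar\'e duality: $H^{2d}_\Prism(X)$ is free of rank one, and the cup product pairing on $R\Gamma_\Prism(X)$ with values in $H^{2d}_\Prism(X)[-2d]$ is perfect.
\item If $X$ is defined over a complete discretely valued subfield of $C$ with perfect residue field, then each $\phi^*H^i_\Prism(X)$ is a Breuil--Kisin--Fargues module.
\end{enumerate}
\end{mainthm}

The bound on $p$ depends only on $d$. It does not depend on the degree of $X$ or on the ramification of a field of definition. For example, the theorem covers all surfaces for $p\ge7$ and all threefolds for $p\ge29$.

The main difficulty is finiteness. It follows from the next result.

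\begin{mainthm}\label{thm:hodge}
Let $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item For every smooth proper variety $Y$ over $C$, the external product
$\Hdg(X)\otimes^{\LL}_{\mO_C}\Hdg(Y)\to\Hdg(X\times Y)$ is an isomorphism.
\item Each $\Hdg^i(X)$ is a perfect complex of $\mO_C$-modules.
\item Serre duality refines to a perfect pairing $\Hdg^i(X)\otimes^{\LL}\Hdg^{d-i}(X)\to\mO_C[-d]$.
\end{enumerate}
\end{mainthm}

Let us outline the proof. Given (1), the class of the diagonal lies in $\Hdg(X)\otimes\Hdg(X)$, so it acts on $\Hdg(X)$ through a perfect complex. We show that it acts invertibly, which gives (2) and (3). The formula (1) is local: it concerns the adic spectrum of $V\otimes_{\mO_C}W$ for two valuation rings $V$ and $W$. When $V$ is replaced by a smooth or semistable algebra, the formula follows from a computation on annuli over arbitrary valued fields (Section \ref{sec:forms}).

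To pass to valuation rings we use a weak form of local uniformization (Section \ref{sec:lu}), and this is where $(d+1)!$ appears. Geometric invariant theory provides a projection to affine space whose local degree at a given valuation is at most $(d+1)!$. For larger $p$ the projection is not wildly ramified, so it remains to treat rational function fields. This can be done one variable at a time. The resulting statement requires the value group to be that of the base field, and we remove this restriction by descent in Section \ref{sec:kunneth}. Theorem \ref{thm:main} then follows by applying the derived comparison theorems of \cite{KY} to valuation rings.

\begin{mainrmk}[Earlier work]
For arbitrary $X$, a finite free Breuil--Kisin--Fargues module can be built from \'etale cohomology modulo torsion and its $B^+_{\mathrm{dR}}$-lattice \cite[Theorems 4.28 and 13.1]{BMS}. That construction does not see torsion or integral Hodge cohomology. Independence of the semistable model was proved in \cite{CK} under torsion-freeness hypotheses. Merici, R\"ulling and Saito \cite{MRS} construct lattices in the cohomology of the structure sheaf without a model. In characteristic $p$, the analogous finiteness theorem of Ertl, Shiho and Sprang \cite{ESS} assumes resolution of singularities.

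Integral logarithmic forms on valuation rings are studied in \cite{GR,Te2,Hub}, and the cohomology of $\mO^+$ on discs in \cite{vdP}. Our computation on annuli adapts the residue sequence of Milnor and Tate. The use of the diagonal as a substitute for resolution is in the spirit of \cite{CR}. The projection in Section \ref{sec:lu} combines Albanese's method, which Abhyankar used for threefolds with $p>5$ \cite{Ab}, with Mumford's multiplicity bound for Chow semistable varieties \cite{Mu}. The one-variable step combines MacLane's polynomials of minimal degree \cite{Ma} with a theorem of Tang \cite{Ta}. The uniformization theorems of \cite{dJ,Te1} hold for all $p$, but they enlarge the function field by an extension whose degree may be divisible by $p$.
\end{mainrmk}

\begin{mainrmk}[Limitations]
We do not prove Theorems \ref{thm:main} and \ref{thm:hodge} for $p\le(d+1)!$. The hypothesis enters only through Theorem \ref{thm:lu}. We also do not treat non-algebraic rigid spaces.
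\end{mainrmk}

\subsection*{Conventions}
Varieties are connected. For a complex, $-/p$ is the derived reduction. Sheaves of complexes are objects of the derived $\infty$-category. An algebra is \emph{ind-smooth} if it is a filtered colimit of smooth algebras. Equivalently, every map to it from a finitely presented algebra factors through a smooth one.

Valuations are written multiplicatively and may have any rank. A \emph{$p$-adic valuation ring} is a valuation ring $V\supset\mO_C$ such that $p$ is a nonunit and $V[1/p]$ is a field. For any valuation ring $V\supset\mO_C$ with fraction field $K$, let $\Omega^i_+(V)\subset\Omega^i_{K/C}$ be the $V$-span of the forms $\dlog b_1\wedge\dots\wedge\dlog b_i$ with $b_j\in K^\times$. Put $\Omega_+(V)=\bigoplus_i\Omega^i_+(V)$. This module is torsion-free, hence flat, and it is the exterior algebra on $\Omega^1_+(V)$. We write $\bigwedge(\dlog t)$ for the exterior algebra over $\Z$ on one generator.

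\section{Valuation rings in large residue characteristic}\label{sec:lu}

In this section $F$ is an algebraically closed field of characteristic $0$, and $R$ is a valuation ring of $F$, with maximal ideal $\fm_R$ and residue field $\kappa$. We prove the following.

\begin{theorem}\label{thm:lu}
Assume that $R$ has finite rank, and that the characteristic of $\kappa$ is $0$ or greater than $(d+1)!$. Let $R\subset V$ be an extension of valuation rings with the same value group. If the fraction field $K$ of $V$ has transcendence degree at most $d$ over $F$, then $V$ is ind-smooth over $R$.
\end{theorem}

We will use Tang's slicing criterion.

\begin{theorem}[{\cite[Theorem 1.2]{Ta}}]\label{thm:tang}
Let $B$ be a flat algebra over a ring $A$, and let $a\in A$. If $B[1/a]$ is ind-smooth over $A[1/a]$ and $B/aB$ is ind-smooth over $A/aA$, then $B$ is ind-smooth over $A$.
\end{theorem}

\subsection{Projections of small local degree}

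\begin{proposition}\label{prop:projection}
Let $R\subset V$ be an extension of valuation rings, with $K/F$ finitely generated of transcendence degree $n\ge1$. Let $e$ be the transcendence degree of the residue field extension. There is a transcendence basis $t_1,\dots,t_n\in V$ such that the residues of $t_1,\dots,t_e$ are algebraically independent over $\kappa$, and the strict henselizations satisfy
\[
[K^{\mathrm{sh}}:F(t_1,\dots,t_n)^{\mathrm{sh}}]\le(n+1)!.
\]
\end{proposition}

\begin{proof}
\emph{(1) A linear series.} Choose a finite subset of $V$ which contains $1$, generates $K$, and contains $e$ elements with algebraically independent residues. Let $\Lambda_0\subset W_0\subset K$ be its spans over $R$ and over $F$.

Let $W\subset K$ be a nonzero finite-dimensional $F$-subspace. The multiplication map $W\otimes W_0\to K$ is a $K$-point of $\PP(W\otimes W_0)$. Its closure $X_W$ has function field $K$ and homogeneous coordinate ring $\bigoplus_m(WW_0)^m$. Let $D(W)$ be the degree of $X_W$, and put $D(0)=0$. With $a=D(F)$, we have
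\[
\dim W_0^m\sim am^n/n!,\qquad D(W_0^m)=a(m+1)^n.
\]
Fix a large $m$. Among the nonzero subspaces $W\subset W_0^m$, choose one minimizing $\mu=D(W)/\dim W$. Then
\begin{equation}\label{eq:mu}
(n+1)\mu<(n+1)!+1,\qquad D(W)-D(W')\le\mu\dim(W/W')\quad\text{for all }W'\subset W.
\end{equation}

\emph{(2) Semistability.} Let $\Ch(s_0,\dots,s_n)$ be the Chow form of $X_W$. It has degree $D(W)$ in each $s_i\in W\otimes W_0$ and is invariant under $\SL_{n+1}$. It vanishes when the $s_i$ have a common zero on $X_W$. We claim that it is semistable for $\SL(W)$.

Its total degree is $(n+1)\mu\dim W$. Take a basis $(e_i)$ of $W$ and integers $w_i\ge0$, and give weight $w_i$ to the coordinates along $e_i\otimes W_0$. By the Hilbert--Mumford criterion, the claim amounts to the following, for all such choices:
\begin{equation}\label{eq:HM}
\text{some monomial of $\Ch$ has weight at most }(n+1)\mu\textstyle\sum_iw_i.
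\end{equation}
By \cite[Theorem 2.9 and Proposition 2.11]{Mu}, the least weight of a monomial of $\Ch$ is $\lim_m(n+1)!\,w(m)/m^{n+1}$. Here $w(m)$ is the least total weight of a basis of $(WW_0)^m$ consisting of monomials.

Let $W_\lambda$ be the span of the $e_i$ with $w_i\le\lambda$. The span of the monomials of weight at most $m\lambda$ contains $(W_\lambda W_0)^m$. Hence
\[
w(m)\le m\int_0^\infty\bigl(\dim(WW_0)^m-\dim(W_\lambda W_0)^m\bigr)\,d\lambda.
\]
So the limit is at most $(n+1)\int_0^\infty(D(W)-D(W_\lambda))\,d\lambda$. Now \eqref{eq:HM} follows from \eqref{eq:mu}.

\emph{(3) A lattice.} We claim that for some $R$-lattice $\Lambda\subset W$, a scalar multiple of $\Ch$ is integral on $E=\Lambda\otimes\Lambda_0$ and has semistable reduction $\overline{\Ch}$.

Fix bases of $W$ and $\Lambda_0$. Then $\Ch$ is an $F$-point of a representation $\mathbb V$ of $G=\SL_{\dim W}$ defined over $\Z$. The ring $\Z[\mathbb V]^G$ has finitely many homogeneous generators $f_j$ of positive degree \cite{Se}. By (2) we may scale $\Ch$ so that $\max_j|f_j(\Ch)|=1$.

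Let $B$ be the image of the map $R[\mathbb V]\to F[G]$ given by $g\mapsto g\cdot\Ch$. Geometric reductivity over an arbitrary base \cite{FvdK} says that $B^G$ is integral over the image of $R[\mathbb V]^G$, which is $R$. Thus $B\cap F=R$, and so $\fm_RB\ne B$. Hence some valuation ring of $F(G)$ contains $B$ and dominates $R$. By model completeness of algebraically closed valued fields, there is $g\in G(F)$ such that $g\cdot\Ch$ has coefficients in $R$ (this is obvious if $R=F$). Some $f_j$ is a unit at this point, so the reduction is semistable. This proves the claim.

\emph{(4) The projection.} Compose $V$ with a valuation of its residue field which is trivial on $\kappa$ and has residue field $\kappa$. We get a valuation ring $V^\sharp\subset V$ dominating $R$. Multiply the map $E\to K$ by an element of $K^\times$, to get a map $x\colon E\to V^\sharp$ with nonzero reduction $\bar x\colon\overline E\to\kappa$. Then $\bar x=\ell\otimes\ell_0$ for linear forms $\ell$ on $\overline\Lambda$ and $\ell_0$ on $\overline\Lambda_0$.

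Let $y_i$ be the value of $\bar x$ on the $i$-th argument of $\overline{\Ch}$. Let $\nu$ be maximal such that $\overline{\Ch}\in(y_0,\dots,y_n)^\nu$. Apply \eqref{eq:HM} to $\overline{\Ch}$, with weight $0$ on $\ker\ell$ and weight $1$ on a complementary vector. This gives $\nu\le(n+1)\mu$, so $\nu\le(n+1)!$.

Split off $\ker\bar x$ from $\overline E$. The part of $\overline{\Ch}$ of degree $\nu$ in $y$ is nonzero and invariant under $\SL_{n+1}$. So it stays nonzero after setting $y=(1,0,\dots,0)$. Therefore there are $s_1,\dots,s_n\in E$ with $\bar x(\bar s_i)=0$ such that
\[
\overline\Phi(\sigma)=\overline{\Ch}(\sigma,\bar s_1,\dots,\bar s_n)\quad\text{is not divisible by }\bar x(\sigma)^{\nu+1}.
\]
Choose $s_0\in E$ with $\overline\Phi(\bar s_0)\ne0$ and $\bar x(\bar s_0)\ne0$. Rescale $x$ so that $x(s_0)=1$. Put $t_i=x(s_i)$ and
\[
\Phi(\sigma)=\Ch(\sigma,s_1-t_1s_0,\dots,s_n-t_ns_0).
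\]
This polynomial has coefficients in $R[t]\subset V^\sharp$ and reduces to $\overline\Phi$. It vanishes on the kernel of $x$ in $E\otimes K$, so it is divisible by $x$.

The element $\Phi(s_0)=\Ch(s_0,\dots,s_n)$ is a unit of $R$. For $\sigma\in E$, the element $x(\sigma)$ is a root of $T\mapsto\Phi(\sigma-Ts_0)$, so it is integral over $R[t]$. Thus $t$ is a transcendence basis. Moreover, the residues in $V$ of the elements of $\Lambda_0$ are algebraic over the field generated by the residues of the $t_i$. After reordering, the residues of $t_1,\dots,t_e$ are algebraically independent.

Extend $V^\sharp$ and $V$ compatibly to an algebraic closure of $K$. The inertia group of $V$ over $F(t)$ is contained in that of $V^\sharp$. So the conjugates of $x$ under this group are pairwise nonproportional linear factors of $\Phi$, all reducing to $\bar x$. By Gauss's lemma there are at most $\nu$ of them. Their number is $[K^{\mathrm{sh}}:F(t)^{\mathrm{sh}}]$.
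\end{proof}

\subsection{Adjoining one variable}

\begin{lemma}\label{lem:maclane}
Let $F\subset K_0\subset K=K_0(t)$ be valued fields with the same nontrivial value group $\Gamma$, where $t$ is transcendental over $K_0$. Assume that the residue field extension of $K/K_0$ is algebraic. Assume also that the valuation ring of every finite valued extension of $K_0$ is ind-smooth over $R$. Let $V$ be the valuation ring of $K$, and let $\pi\in R$ satisfy $\sqrt{(\pi)}=\fm_R$. Then $V/\pi$ is ind-smooth over $R/\pi$.
\end{lemma}

\begin{proof}
Extend the valuation to $\overline K_0(t)$. This field has the same value group and residue field as $\overline K_0$. Hence the set of distances $|t-a|$, for $a\in\overline K_0$, has no minimum. Consider the $r\in\Gamma$ for which
\[
D_r=\{a\in\overline K_0:|t-a|\le r\}
\]
is nonempty. These balls are nested and have empty intersection.

Let $\|\cdot\|_r$ be the Gauss valuation of $D_r$, so that $\|t-a\|_r=\max(r,|t-a|)$. Suppose that $f\in K$ has no pole in $D_r$. Factoring $f$ shows that $|f|$, the values $|f(a)|$ for $a\in D_r$, and $\|f\|_{r'}$ for $r'\le r$ are all at most $\|f\|_r$. They are all equal to $\|f\|_r$ if $f$ also has no zero in $D_r$. So $V$ is the increasing union of the rings
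\[
A_r=\{f\in K: f\text{ has no pole in }D_r,\ \|f\|_r\le1\}.
\]
It suffices to show that, for cofinally many $r$, the map $A_r/\pi\to V/\pi$ factors through an ind-smooth $R/\pi$-algebra.

Let $n(r)$ be the least degree over $K_0$ of an element of $D_r$. This function is monotone and integer valued, and every nontrivial interval in $\Gamma$ is infinite. So there are cofinally many pairs $r'<r$ with $n(r')=n(r)$. Fix one. Choose $a\in D_{r'}$ of degree $n(r)$, with minimal polynomial $P$. Put $\tau=P/c$, where $c\in F$ and $|c|=\|P\|_r$. Then $|\tau|\le r'/r<1$.

A nonzero polynomial $g\in K_0[t]$ of degree less than $n(r)$ has no zero in $D_r$, so $\|g\|_r=|g(a)|$. Hence evaluation at $a$ maps $A_r$ \emph{onto} the valuation ring $V_a$ of $K_0(a)$. The kernel is $\tau A_r$, because $\|\cdot\|_r$ is multiplicative. Thus $A_r/\tau=V_a$.

Choose $\pi'\in R$ with $\max(|\tau|,|\pi|)\le|\pi'|<1$. The map $A_r\to V$ factors through
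\[
B=A_r[y]/(\pi'y-\tau).
\]
Let $b\in R$ be nonzero. Since $A_r$ is a domain and $A_r/\tau$ has no $b$-torsion, $\tau$ is a nonzerodivisor in $A_r/b$. So $\pi'y-\tau$ is a nonzerodivisor in $(A_r/b)[y]$, and $B$ has no $b$-torsion. Thus $B$ is flat over $R$.

Now $B/\pi'=(V_a/\pi')[y]$ is ind-smooth over $R/\pi'$, and $\pi'$ is nilpotent in $R/\pi$. By Theorem \ref{thm:tang}, $B/\pi$ is ind-smooth over $R/\pi$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:lu}]
We may assume that $K/F$ is finitely generated. We use induction on the transcendence degree $n$, and then on the rank of $R$. The cases where either is zero are clear.

Choose $t_1,\dots,t_n$ as in Proposition \ref{prop:projection}. The extension $K^{\mathrm{sh}}/F(t)^{\mathrm{sh}}$ has ramification index $1$. By Ostrowski's lemma, its degree is a power of the characteristic exponent of $\kappa$. The degree is also at most $(d+1)!$, so it is $1$. Thus $V$ is ind-\'etale over $V\cap F(t)$, and we may assume that $K=F(t_1,\dots,t_n)$.

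If $e=n$, then $V$ is a localization of $R[t_1,\dots,t_n]$. Suppose that $e<n$. Since $R$ has finite rank, there is $\pi$ with $\sqrt{(\pi)}=\fm_R$. By induction on $n$, Lemma \ref{lem:maclane} applies to $K_0=F(t_1,\dots,t_{n-1})$, so $V/\pi$ is ind-smooth over $R/\pi$. By induction on the rank, $V[1/\pi]$ is ind-smooth over $R[1/\pi]$. Theorem \ref{thm:tang} finishes the proof.
\end{proof}

\section{Integral differential forms}\label{sec:forms}

In this section we compute the cohomology of $\Omega^i_+/p$ on annuli and on semistable algebras. There is no restriction on $p$.

\subsection{Local properties}
For an $\mO_C$-algebra $A$, let $S(A)$ be the spectral space $\spa(A[1/p],A)$, formed with the $p$-adic topology. A point $x$ consists of a prime of $A[1/p]$, with residue field $k(x)$, and a $p$-adic valuation ring $V_x$ of $k(x)$ containing the image of $A$. The generizations of $x$ correspond to the $p$-adic localizations of $V_x$. The space $X^{\ad}$ is glued from finitely many $S(A)$, using any proper flat model of $X$.

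Define $\mO$, $\mO^+$, $\Omega^i$ and $\Omega^i_+$ on $S(A)$ as in Definition \ref{def:main}. The kernel of $\Omega^i_x\to\Omega^i_{k(x)/C}$ is additively generated by forms $f\eta$ and $df\wedge\eta$, where $f(x)=0$ and $\eta$ is a product of $\dlog$'s. It lies in $\Omega^i_{+,x}$, since $f\in\mO_x^+$ and $df=(1+f)\dlog(1+f)$. It is also a $\Q$-vector space. So if we put
\[
\omega=\bigoplus_i\Omega^i_+/p,\qquad H(A)=R\Gamma(S(A),\omega),
\]
then $\omega_x=\Omega_+(V_x)/p$. In particular, $H(V)=\Omega_+(V)/p$ for a $p$-adic valuation ring $V$, and this module is flat over $\mO_C/p$.

Cohomology is continuous on cofiltered limits of spectral spaces. So $H$ commutes with filtered colimits. Moreover, for a map $A\to B$ inducing $g\colon S(B)\to S(A)$, we have
\begin{equation}\label{eq:stalk}
(Rg_*\omega)_x=H(V_x\otimes_AB).
\end{equation}
Indeed, $S(V_x\otimes_AB)$ is the preimage of the set of generizations of $x$, and the two sheaves $\omega$ on it have the same stalks. We will also use that $R\Gamma(S(A),-)$ commutes with tensoring by flat modules.

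\begin{lemma}\label{lem:etale}
If $A\to B$ is ind-\'etale, then $H(B)=H(A)\otimes_AB$.
\end{lemma}

\begin{proof}
We may assume that the map is \'etale. The local rings of $B_x=V_x\otimes_AB$ are valuation rings, unramified over localizations of $V_x$. So $S(B_x)=\spec(B_x/p)$, and on it $\omega$ is the quasi-coherent sheaf attached to $\omega_x\otimes_AB$. By \eqref{eq:stalk}, $Rg_*\omega=\omega\otimes_AB$.
\end{proof}

\subsection{Traces}

\begin{lemma}\label{lem:trace}
Let $V\supset\mO_C$ be a valuation ring with fraction field $K$, and let $L/K$ be finite. If $a\in L$ is integral over $V$ and $b_j\in L^\times$, then
\[
\Tr_{L/K}(a\dlog b_1\wedge\dots\wedge\dlog b_i)\in\Omega^i_+(V).
\]
\end{lemma}

\begin{proof}
The case $i=0$ is clear. Let $V'$ be the valuation ring of the maximal tame extension of $K^{\mathrm{sh}}$. Then $\Omega_+(V')=V'\otimes_V\Omega_+(V)$, since a finite tame extension of $K^{\mathrm{sh}}$ has an orthogonal basis of radicals. By faithful flatness we may replace $V$ by $V'$. So we may assume that $K$ is henselian, with pro-$p$ absolute Galois group, and then that $[L:K]=p$.

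In this situation $K^M_i(L)$ is generated by the symbols $\{b,c_2,\dots,c_i\}$ with $c_j\in K^\times$. This is a lemma of Bass and Tate \cite[Corollary 7.2.10]{GS}. So it suffices to treat $\Tr(a\dlog b)$. We may multiply $b$ by an element of $K^\times$, which leaves two cases.

Suppose that $b$ is a unit. Choose a finite free $V$-lattice in $L$ stable under $a$, $b$ and $b^{-1}$. Let $\mathsf a$ and $\mathsf b$ be the matrices of $a$ and $b$ in a basis of it. In this basis the differential of $L$ is $d+\theta$, for a matrix $\theta$ of forms. So $db$ has matrix $d\mathsf b+[\theta,\mathsf b]$. Since $\mathsf a$ and $\mathsf b$ commute, the commutator does not contribute to the trace. Thus $\Tr(a\dlog b)=\Tr(\mathsf a\mathsf b^{-1}d\mathsf b)$, which lies in $\Omega^1_+(V)$.

Suppose that $|b|\notin|K^\times|$. Then $a=\sum_{0\le j<p}a_jb^j$ with $a_j\in K$ and $|a_jb^j|\le1$. We get
\[
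\Tr(a\dlog b)=a_0\dlog N_{L/K}(b)+\sum_{0<j<p}j^{-1}a_j\,d\Tr(b^j).
\]
This lies in $\Omega^1_+(V)$, because $|a_j\Tr(b^j)|\le1$.
\end{proof}

\subsection{Annuli}

\begin{notation}
Let $V$ be a $p$-adic valuation ring with fraction field $K$. For $\rho\in|K^\times|\otimes\Q$, put $|\sum a_jt^j|_\rho=\max|a_j|\rho^j$. Let $V(\rho)\subset K(t)$ be the valuation ring of this Gauss valuation. For $I=[\rho_1,\rho_2]$, put
\[
V_I=K[t^{\pm1}]\cap V(\rho_1)\cap V(\rho_2),\qquad V_\rho=V_{[\rho,\rho]}.
\]
These rings are graded by the degree in $t$. Call $h\in V_\rho$ \emph{primitive} if its constant term is $1$. Dividing a denominator by a dominant monomial shows that $V(\rho)$ is obtained from $V_\rho$ by inverting the primitive elements.
\end{notation}

\begin{lemma}\label{lem:mccoy}
Primitive elements act injectively on every graded $V_\rho$-module $N$. Consequently $N\to N\otimes_{V_\rho}V(\rho)^{\mathrm h}$ is injective, where $\mathrm h$ denotes henselization.
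\end{lemma}

\begin{proof}
Embed $N$ in $N[T^{\pm1}]$ by $\sum n_j\mapsto\sum n_jT^j$. A primitive element then acts by a Laurent polynomial with a coefficient equal to $1$. By McCoy's theorem for modules, this action is injective. The second assertion follows because henselization is faithfully flat.
\end{proof}

\begin{proposition}\label{prop:annulus}
The complex $H(V_I)$ is concentrated in degree $0$, where it equals $V_I\otimes_V(\Omega_+(V)/p)\otimes\bigwedge(\dlog t)$.
\end{proposition}

\begin{proof}
Let $Z$ be the Riemann--Zariski space of the valuation rings $B$ of $K(t)$ containing $V_I$. It is the limit of the integral projective birational $V_I$-schemes, which we call models. The map $x\mapsto\mO^+_x$ identifies $S(V_I)$ with the closed subset of $Z$ where $p$ is a nonunit.

Let $\mG^i$ be the subsheaf of the constant sheaf $\Omega^i_{K(t)/C}$ with stalks $\Omega^i_+(B)$. For a closed point $z$ of $\spec K[t^{\pm1}]$, let $Z_z\subset Z$ be the closed set of those $B$ contained in the local ring at $z$. Then $Z_z=\spec B_z$, where $B_z\subset K(z)$ is the Pr\"ufer domain generated by the image of $V_I$ and the integral closure of $V$. Let $\mG^i_z$ be the quasi-coherent sheaf on $Z_z$ attached to the $B_z$-span of the products of $\dlog$'s in $\Omega^i_{K(z)/C}$.

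Sections of $\mG^i$ have logarithmic poles. Taking residues gives an exact sequence
\begin{equation}\label{eq:residue}
0\to\mathcal W^i\to\mG^i\to\bigoplus_z\mG^{i-1}_z\to0,
\end{equation}
where $\mathcal W^i$ consists of the forms without poles. The restriction of $\mathcal W^i$ to $S(V_I)$ is $\Omega^i_+$. Indeed, let $P$ be an equation of $z$. At a point over $z$, a section of $\mG^i$ has the form $\eta_1+\dlog P\wedge\eta_2$ with $\eta_1,\eta_2$ in $\Omega^\bullet_+$. If $\eta_2$ restricts to zero on $z$, then the second term lies in $dP\wedge\Omega^{i-1}\subset\Omega^i_+$.

It remains to compute $R\Gamma(Z,\mathcal W^i)$.

\emph{(1) We have $H^1(Z,\mO_Z)=0$.} All models become $\spec K[t^{\pm1}]$ after inverting $p$, so this group is $p$-power torsion. It suffices to show that every section $s$ of $\mO_Z/p$ comes from $V_I$.

Extend $V$ to a valuation ring $\overline V$ of $\overline K$, and let $\overline Z\to Z$ be the corresponding surjection. Over $\overline K$, rational functions factor into linear terms. So $\overline Z$ is the limit of the usual nodal models, obtained by inserting trees of projective lines. These models are normal, and each arises from the previous one by blowing up an ideal with locally two generators. Such a blow-up is locally closed inside a $\PP^1$-bundle, so its structure sheaf has no higher direct images. Hence $H^1(\overline Z,\mO)=0$, and the pullback of $s$ comes from some $f\in\overline V_I$.

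Let $\rho$ be $\rho_1$ or $\rho_2$. Write the germ of $s$ at $V(\rho)$ as $g/h$, with $g,h\in V_\rho$ and $h$ primitive. Then $h$ kills the class of $f$ in the graded module $\overline V_\rho/(V_\rho+p\overline V_\rho)$. By Lemma \ref{lem:mccoy}, this class is zero. Use $\rho_2$ for the terms of nonnegative degree and $\rho_1$ for the others. We find that $f\in V_I+p\overline V_I$. Pullback to $\overline Z$ is injective on the stalks of $\mO_Z/p$, so $s$ comes from $V_I$.

\emph{(2) We have $H^j(Z,\mG^i)=0$ for $j>0$.} The fibers of a model over $\spec V_I$ have dimension at most $1$. So finite locally free $\mO_Z$-modules have no cohomology in degrees at least $2$ \cite[Tag 0E7D]{SP}. The sheaf $\mG^i$ is generated by global sections, namely the products of $\dlog$'s. So it is a filtered union of quotients of finite free modules. These quotients and the corresponding kernels are finite locally free, because the stalks of $\mO_Z$ are valuation rings. The claim now follows from (1).

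\emph{(3) The residue map is surjective on global sections.} Its image is a $V_I$-module. So it suffices to lift $\beta=a\dlog b_1\wedge\dots\wedge\dlog b_{i-1}$, with $b_j\in K(z)^\times$ and $a\in K(z)$ integral over $V$. By Lemma \ref{lem:trace}, the form
\[
\Tr_{K(z)(t)/K(t)}\bigl(\dlog(t-t(z))\wedge\beta\bigr)
\]
is a global section of $\mG^i$. It has residue $\beta$ at $z$ and no other pole on $\spec K[t^{\pm1}]$. By \eqref{eq:residue} and (2), $\mathcal W^i$ has no higher cohomology.

\emph{(4) Global sections.} For nonzero $g=\sum a_jt^j$, we have
\[
\dlog g=\sum_{a_j\ne0}\frac{a_jt^j}{g}\,(\dlog a_j+j\dlog t).
\]
Hence $\Omega_+(V(\rho))=V(\rho)\otimes_V\Omega_+(V)\otimes\bigwedge(\dlog t)$. A global section of $\bigoplus_i\mathcal W^i$ is regular on $\spec K[t^{\pm1}]$ and integral at $V(\rho_1)$ and $V(\rho_2)$. Since $\Omega_+(V)$ is flat, it lies in $V_I\otimes_V\Omega_+(V)\otimes\bigwedge(\dlog t)$. The reverse inclusion is clear.
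\end{proof}

\begin{corollary}\label{cor:semistable}\leavevmode
\begin{enumerate}
\item Let $y\in A$ be invertible in $A[1/p]$, and let $B=A[u,v]/(uv-y)$. Then $H(B)=H(A)\otimes_AB\otimes\bigwedge(\dlog u)$.
\item Let $B$ be \'etale over $\mO_C[t_0,\dots,t_r,t_{r+1}^{\pm1},\dots,t_d^{\pm1}]/(t_0\cdots t_r-\varpi)$, with $0\ne\varpi\in\mO_C$. Then $H(B)=\bigoplus_i\Omega^i_{B/\mO_C,\log}/p$, in degree $0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply \eqref{eq:stalk} and Proposition \ref{prop:annulus} with $I=[\,|y(x)|,1]$. The algebra in (2) is obtained from $\mO_C$ by steps as in (1), followed by an \'etale map.
\end{proof}

\section{The K\"unneth formula}\label{sec:kunneth}

From now on we assume that $p>(d+1)!$.

\subsection{Enlarging the base field}
Theorem \ref{thm:lu} does not apply directly to every point of $X^{\ad}$, because the value group may be larger than $|C^\times|$. The next lemma deals with this.

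\begin{lemma}\label{lem:tower}
Let $V$ be a $p$-adic valuation ring of transcendence degree at most $d$ over $C$. There are chains of $p$-adic valuation rings $V=V_0\subset\dots\subset V_r$ and $\mO_C=R_0\subset\dots\subset R_r$, with $R_j\subset V_j$, such that:
\begin{enumerate}
\item $V_{j+1}$ is a filtered union of rings of the form $V_j(\rho)^{\mathrm h}$;
\item $R_{j+1}$ is obtained from algebras $R_j[u,v]/(uv-c)$, with $c\ne0$, by ind-\'etale maps and filtered colimits;
\item the fraction field of $R_r$ is algebraically closed, and $V_r$ is ind-smooth over $R_r$, of transcendence degree at most $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $R_j\subset V_j$ has been constructed, with fraction fields $F\subset K$, where $F$ is algebraically closed. If the value groups agree, we stop and apply Theorem \ref{thm:lu}.

Otherwise choose $x\in K^\times$ with $|x|\notin|F^\times|$. Give $K(s)$ the Gauss valuation with $|s|=|x|$, and extend it to an algebraic closure. Let $R_{j+1}$ be the valuation ring of $F'=\overline{F(s)}$, and let $V_{j+1}$ be that of $(KF')^{\mathrm h}$. The relative transcendence degree is unchanged. The quotient of the value groups is torsion-free, and its rank drops by one. So the process stops.

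Let $L$ be a finite extension of $F(s)^{\mathrm h}$. It has the same residue field as $F$, and its value group is $|F^\times|\times|t|^{\Z}$ for some $t\in L$. The generalized stability theorem \cite[Theorem 1.1]{Ku} says that $F(t)^{\mathrm h}$ is defectless. Hence $L=F(t)^{\mathrm h}$.

For some $c\in F^\times$ and $n\ne0$, the element $ct^n/s$ is a unit, and its residue comes from $F$. So $ct^n/x$ is a unit whose residue is transcendental over the residue field of $K$. This excludes cancellation among the dominant terms of a polynomial in $K[t]$. Thus $K(t)$ carries the Gauss valuation of radius $|t|$, and $(KL)^{\mathrm h}=K(t)^{\mathrm h}$. This proves (1).

For (2), the valuation ring of $F(t)$ is a localization of the union of the rings $R_j[t/a,b/t]$, where $a,b\in F^\times$ and $|b|<|t|<|a|$.
\end{proof}

\subsection{Products of valuation rings}

\begin{theorem}\label{thm:local}
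Let $V$ be as in Lemma \ref{lem:tower}, and let $W$ be any $p$-adic valuation ring. Then $H(V)\otimes_{\mO_C/p}H(W)\to H(V\otimes_{\mO_C}W)$ is an isomorphism.
\end{theorem}

\begin{proof}
For an $\mO_C$-algebra $A$, let $Q(A)$ be the cone of $H(A)\otimes H(W)\to H(A\otimes W)$. The functor $Q$ commutes with filtered colimits and with ind-\'etale base change. By Corollary \ref{cor:semistable}(1), its vanishing passes from $A$ to $A[u,v]/(uv-y)$. A smooth algebra is Zariski locally \'etale over a Laurent polynomial ring, so the vanishing also passes to ind-smooth $A$-algebras. Since $Q(\mO_C)=0$, Lemma \ref{lem:tower} gives $Q(R_r)=0$, and then $Q(V_r)=0$.

By Lemma \ref{lem:tower}(1), it now suffices to show that $Q(V)\to Q(V(\rho)^{\mathrm h})$ is injective on cohomology, for every $p$-adic valuation ring $V$.

Write $\rho^n=|y|$, with $n\ge1$ and $y\in V[1/p]^\times$. Let $A$ be $V$ or $V\otimes W$, and consider $g\colon S(V_\rho\otimes_VA)\to S(A)$. For $x\in S(A)$, the rings $V_\rho\otimes_VV_x$ and $(V_x)_\rho$ agree after inverting $p$. Both are integral over $V_x[(t^n/y)^{\pm1}]$. So they have the same adic spectrum. By \eqref{eq:stalk} and Proposition \ref{prop:annulus},
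\[
Rg_*\omega=\bigoplus_{j\in\Z}\mathcal I_jt^j\otimes_{\mO^+}\omega\otimes\bigwedge(\dlog t),
\qquad\mathcal I_j=\{a\in\mO:a^ny^j\in\mO^+\}.
\]
Here $\mathcal I_0=\mO^+$. Therefore $H^*Q(V_\rho)$ is a graded $V_\rho$-module which contains $H^*Q(V)$ as a direct summand of its degree zero part. We conclude by Lemmas \ref{lem:etale} and \ref{lem:mccoy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hodge}(1)]
Since $\Omega^i_+[1/p]=\Omega^i$, we have
\begin{equation}\label{eq:fibers}
\Hdg^i(X)[1/p]=R\Gamma(X,\Omega^i_{X/C}),\qquad\Hdg(X)/p=R\Gamma(X^{\ad},\omega).
\end{equation}
After inverting $p$, the assertion is the usual K\"unneth formula. Modulo $p$, it suffices to prove that $H(A)\otimes^{\LL}H(B)=H(A\otimes B)$, where $\spec A$ and $\spec B$ are affine opens in models of $X$ and $Y$.

First replace $B$ by a $p$-adic valuation ring $W$. By \eqref{eq:stalk} and Theorem \ref{thm:local}, the derived direct image of $\omega$ on $S(A)$ is $\omega\otimes H(W)$. So $H(A\otimes W)=H(A)\otimes H(W)$.

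By \eqref{eq:stalk} again, the derived direct image of $\omega$ under $S(A\otimes B)\to S(B)$ is $H(A)\otimes^{\LL}\omega$. The spectral space $S(B)$ has finite Krull dimension, hence finite cohomological dimension. So $R\Gamma(S(B),-)$ commutes with all colimits, and the formula follows.
\end{proof}

\section{Finiteness and duality}

In this section we finish the proof of Theorem \ref{thm:hodge}. Let $\tr\colon H^d(X,\Omega^d_{X/C})\to C$ be the trace of Serre duality.

\begin{lemma}\label{lem:integraltrace}
The trace maps $H^d(\Hdg^d(X))$ into $\mO_C$.
\end{lemma}

\begin{proof}
For $X=\PP^d$, Corollary \ref{cor:semistable} and \eqref{eq:fibers} give $\Hdg^d(\PP^d)=R\Gamma(\PP^d_{\mO_C},\Omega^d)$, so the claim holds.

The trace is compatible with birational pullback. By resolution of singularities over $C$, we may therefore assume that there is a generically finite morphism $f\colon X\to\PP^d$. By Grauert--Riemenschneider vanishing, $H^d(X,\Omega^d)=H^d(\PP^d,f_*\Omega^d)$. The trace of $X$ is obtained from that of $\PP^d$ through $\Tr\colon f_*\Omega^d\to\Omega^d$.

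Put $\mathcal T=\Omega^d/\Omega^d_+$ on both adic spaces. Then $\Hdg^d(X)$ is the fiber of $R\Gamma(X,\Omega^d)\to R\Gamma(X^{\ad},\mathcal T)$. The stalk $\mathcal T_x=\Omega^d_{k(x)/C}/\Omega^d_+(V_x)$ vanishes unless $x$ lies over the generic point. So the same holds for $(Rf_*\mathcal T)_y$.

Let $y$ lie over the generic point, and let $B$ be the integral closure of $V_y$ in $C(X)$. The preimage of the set of generizations of $y$ is $\spec(B/p)$, and on it $\mathcal T$ comes from a quasi-coherent sheaf on $\spec B$. Hence $(Rf_*\mathcal T)_y$ is concentrated in degree $0$. It is the quotient of $\Omega^d_{C(X)/C}$ by the $B$-span of the products of $\dlog$'s.

By Lemma \ref{lem:trace}, $\Tr$ therefore induces a map $Rf_*\mathcal T=f_*\mathcal T\to\mathcal T$. So $\Tr$ sends the image of $H^d(\Hdg^d(X))$ into the image of $H^d(\Hdg^d(\PP^d))$.
\end{proof}

The space $X^{\ad}$ has Krull dimension $d$. So $\Hdg^i(X)/p$ and $\Hdg^i(X)[1/p]$ lie in degrees $[0,d]$. We need the trace as a map of complexes. The proof above provides it: $\Tr$ induces a map between the fibers $\Hdg^d(X)\to\Hdg^d(\PP^d)=\mO_C[-d]$. We denote this map by $\tr$, and extend it by zero on the other summands of $\Hdg(X)$.

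\begin{proof}[Proof of Theorem \ref{thm:hodge}(2) and (3)]
Put $N=\Hdg(X)$, and let $Z\subset X\times X$ be the diagonal. The Gersten resolution of the Milnor $K$-sheaf \cite{Ke} gives a fundamental class in $H^d_Z(X\times X,\mathcal K^M_d)$. The form attached to a symbol is a section of $\Omega^d_+$. So applying $\dlog$ gives a class
\[
\delta\in H^d(\Hdg^d(X\times X)).
\]
We choose its sign so that $\delta[1/p]$ is the class of the diagonal in Hodge cohomology. Its reduction modulo $p$ comes from a class with support in $Z^{\ad}$.

By Part (1), $\delta$ is a class in $N\otimes^{\LL}N$. Define
\[
u\colon N\to N,\qquad u(a)=(1\otimes\tr)(\delta\cup p_2^*a).
\]
This is the composite of the map $N\to N^\vee[-d]$ given by the trace pairing with contraction against $\delta$. Write $N$ as a filtered colimit of perfect complexes. Then $\delta$ comes from $P\otimes^{\LL}N$ for some perfect $P$ mapping to $N$. So $u$ factors through $P$.

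We claim that $u$ is an isomorphism. After inverting $p$, it is the action of the diagonal on Hodge cohomology, so it is invertible.

Now work modulo $p$. The restriction of $\omega_{X\times X}$ to $Z^{\ad}$ maps isomorphically to $\omega_X$, since the stalks depend only on the valued residue fields. Both $p_1^*$ and $p_2^*$ induce the inverse isomorphism. Cup product with a class supported on $Z^{\ad}$ factors through restriction to $Z^{\ad}$. Hence $\delta\cup p_2^*=\delta\cup p_1^*$ as maps in the derived category. So, up to sign on each summand, $u/p$ is multiplication by $(1\otimes\tr)(\delta)$. This element lies in $H^0(\Hdg^0(X))\subset C$, and it equals $\pm1$ because it does so after inverting $p$. The claim follows.

Thus $N$ is a retract of $P$, and so it is perfect. The map $N\to N^\vee[-d]$ is split injective. After tensoring with $k$, its source and target have the same total dimension. So it is an isomorphism.
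\end{proof}

\section{The comparison theorems}

In this section we prove perfectness and Parts (1)--(5) of Theorem \ref{thm:main}. We use the following results of \cite{KY}, for a pre-log $\mO_C$-algebra $\underline B=(B,P)$. Cotangent and de Rham complexes are relative to $\mO_C$ unless a base is shown, and hats denote $p$-completion.
\begin{itemize}
\item[(a)] The functor $\Prism_{\underline B}$ commutes with completed filtered colimits, and depends only on the $p$-completion and the associated log structure. The complex $\Prism_{\underline B}/\xi$ has an exhaustive multiplicative filtration $\Fil_i$ with graded pieces $(\wedge^i\LL_{\underline B})^\wedge\{-i\}[-i]$ (Section 4.1 of \cite{KY}).
\item[(b)] We have $\phi^*\Prism_{\underline B}/\xi\cong\widehat{\LL}\Omega_{\underline B}$. The Nygaard filtration on $\phi^*\Prism_{\underline B}$ comes with maps $\phi\colon\Fil^i_N\to\xi^i\Prism_{\underline B}$, which induce $\gr^i_N\cong\Fil_i(\Prism_{\underline B}/\xi)\{i\}$. There are fiber sequences $(\xi)\otimes\Fil_N^{i-1}\to\Fil^i_N\to\Fil^i_H\widehat{\LL}\Omega_{\underline B}$ (Sections 5.5 and 5.6).
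\item[(c)] Suppose that $B$ is $p$-torsion-free, and that $P$ is saturated and maps to units of $B[1/p]$. Then $(\Prism_{\underline B}[1/\xi]/p^n)^{\phi=1}\cong R\Gamma_{\et}(\spec\widehat B[1/p],\Z/p^n)$, functorially (Theorem 6.1).
\end{itemize}

\subsection{The stalks}
For a valuation ring $V$, put $\underline V=(V,V\setminus\{0\})$.

\begin{proposition}\label{prop:cartier}
Let $V$ be as in Lemma \ref{lem:tower}. Then $\LL_{\underline V}/p=\Omega^1_+(V)/p$ and $\Fil_H^{d+1}\LL\Omega_{\underline V}/p=0$. Consequently $\LL\Omega_{\underline V}/p=\Omega^\bullet_+(V)/p$.
\end{proposition}

\begin{proof}
We use the chains of Lemma \ref{lem:tower}, starting with $V_r$. Its value group is divisible, so $\LL_{\underline V_r/V_r}/p=0$ \cite[Section 2.3]{KY}. The map $\mO_C/p\to R_r/p$ is relatively perfect. So the maps
\[
\LL\Omega_{\underline V_r}/p\longleftarrow\LL\Omega_{V_r}/p\longrightarrow\LL\Omega_{V_r/R_r}/p
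\]
are isomorphisms on the graded pieces of both the conjugate and the Hodge filtration. Hence they are isomorphisms of Hodge-filtered complexes. Since $V_r$ is ind-smooth over $R_r$, the last term is the ordinary de Rham complex \cite[Corollary 3.10]{Bh1}. Thus $\LL_{\underline V_r}/p$ is a flat $V_r/p$-module, and $\Fil_H^{d+1}\LL\Omega_{\underline V_r}/p=0$.

We descend these two properties from $V_{j+1}$ to $V_j$. To ease notation, write $V=V_j$ and $P=V\setminus\{0\}$. Let $P_\rho\subset V_\rho$ be the monoid of nonzero monomials, and put $\underline V_\rho=(V_\rho,P_\rho)$. This monoid generates the log structure of $\underline{V(\rho)^{\mathrm h}}$. The map $P\to P_\rho$ is injective and integral, with $P_\rho^{\mathrm{gp}}/P^{\mathrm{gp}}=\Z$. Also $V_\rho=V\otimes_{\Z[P]}\Z[P_\rho]$. So $\LL_{\underline V_\rho/\underline V}$ is free on $\dlog t$, by \cite[Lemma 8.23]{Ol} and base change.

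It follows that $\LL_{\underline V_{j+1}/\underline V}$ is flat. By the transitivity triangle, the connective complex $\LL_{\underline V}/p\otimes_VV_{j+1}$ has Tor amplitude in $[0,1]$, so it is flat. By faithful flatness, $\LL_{\underline V}/p$ is flat.

The grading of $\underline V_\rho$ induces a grading on its derived de Rham complex. Modulo $p$, the degree zero part is
\[
\LL\Omega_{\underline V}/p\ \oplus\ \dlog t\wedge\LL\Omega_{\underline V}/p,
\]
compatibly with Hodge filtrations. This is again checked on the conjugate and Hodge graded pieces. For any $\underline B$, the complex $\Fil_H^{d+1}\LL\Omega_{\underline B}/p$ is a $B$-module through Frobenius, and it commutes with strict ind-\'etale base change. So Lemma \ref{lem:mccoy} shows that
\[
\Fil_H^{d+1}\LL\Omega_{\underline V}/p\longrightarrow\Fil_H^{d+1}\LL\Omega_{\underline{V(\rho)^{\mathrm h}}}/p
\]
is injective on cohomology. Passing to the colimit, we see that the source vanishes. This completes the descent.

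Finally, since $\LL_{\underline V}/p$ is discrete, $H^0(\LL_{\underline V})$ is $p$-torsion-free. So it equals its image in $\Omega^1_{V[1/p]/C}$, which is $\Omega^1_+(V)$.
\end{proof}

\subsection{Globalization}

\begin{proof}[Proof of perfectness and of Theorem \ref{thm:main}(1)--(3)]
The map $(\mO^+_x,M_x)\to\underline V_x$ is an isomorphism modulo $p$ on rings, and modulo units on monoids. So, modulo $p$ and $\xi$, the stalks of the sheafified constructions in (a) and (b) are those attached to $\underline V_x$.

By Proposition \ref{prop:cartier}, the filtration on $\Prism_X/\xi$ has graded pieces $(\Omega^i_+)^\wedge\{-i\}[-i]$, for $0\le i\le d$. By the same proposition, $\phi^*\Prism_X/\xi=(\Omega^\bullet_+)^\wedge$.

By Theorem \ref{thm:hodge}, the complexes $\Hdg^i(X)$ and $R\Gamma^+_{\mathrm{dR}}(X)$ are perfect, hence $p$-complete. So they compute the cohomology of $(\Omega^i_+)^\wedge$ and $(\Omega^\bullet_+)^\wedge$. This proves (1) and (2). The complex $R\Gamma_\Prism(X)$ is $\xi$-complete with perfect reduction, so it is perfect.

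By (b) and Proposition \ref{prop:cartier}, the map $(\xi)\otimes\Fil^d_N\to\Fil_N^{d+1}$ is an isomorphism of sheaves. So the reduction modulo $\xi$ of
\begin{equation}\label{eq:nygaard}
\phi\colon\Fil^d_N\longrightarrow\xi^d\Prism_X
\end{equation}
is the isomorphism $\gr^d_N\cong(\Prism_X/\xi)\{d\}$. Hence \eqref{eq:nygaard} is an isomorphism. The cofiber of $\Fil^d_N\to\phi^*\Prism_X$ is a finite extension of complexes of $\mO_C$-modules. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
Put $T(N)=(N[1/\xi]/p^n)^{\phi=1}$. By \cite[Lemma 9.2]{BS}, $T$ commutes with completed filtered colimits of $\xi$-complete complexes with Frobenius. On quasicompact opens $U\subset X^{\ad}$, statement (c) gives maps of presheaves
\[
T(\Prism_X(U))\longleftarrow T(\Prism_{(\mO^+(U),M(U))})\longrightarrow R\Gamma_{\et}(U,\Z/p^n).
\]
The outer terms are sheaves. The first two terms have stalk $T(\Prism_{\underline V_x})$, which by (c) is the Galois cohomology of $\widehat V_x[1/p]$. The stalk of the third term is the \'etale cohomology of $\spa(\widehat V_x[1/p],\widehat V_x)$, which is the same \cite[Corollary 3.2.3]{Hu}. So the outer sheaves agree.

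Taking global sections gives the first isomorphism, since $X$ and its adic space have the same \'etale cohomology \cite[Theorem 3.7.2]{Hu}. A perfect $W(C^\flat)$-complex with invertible Frobenius is the scalar extension of its Frobenius fixed points \cite[Lemma 8.5]{Bh2}. Together with (3), this gives the second isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(5)]
Here a model $\mathfrak X$ is strictly semistable if it is covered by opens $\spec B$ as in Corollary \ref{cor:semistable}(2). It carries the log structure $M_{\mathfrak X}$ generated by $\mO_C\setminus\{0\}$ and the $t_i$. The base pre-log structure $\mO_C^\flat\setminus\{0\}$ on $\Ainf$ is perfectoid, so it does not affect derived log prismatic cohomology \cite[Remark 6.2]{KY}.

The maps $(B,M_{\mathfrak X}(\spec B))\to(\mO^+(S(B)),M(S(B)))$ induce a map from the sheafified derived log prismatic cohomology of $\mathfrak X$ to the direct image of $\Prism_X$ on the special fiber. By (a) and Corollary \ref{cor:semistable}(2), this map is an isomorphism modulo $(p,\xi)$. So it is an isomorphism. Its source computes the log prismatic cohomology of the $p$-adic completion of $\mathfrak X$ \cite[Section 4.2]{KY}.
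\end{proof}

\section{Breuil--Kisin--Fargues modules and torsion}

In this final section we prove the remaining parts of Theorem \ref{thm:main} and give an application. Write $P=R\Gamma_\Prism(X)$.

\subsection{Poincar\'e duality}

\begin{proof}[Proof of Theorem \ref{thm:main}(6)]
Let $\fm$ be the maximal ideal of $\mO_C$. The complex $\Hdg^i(X)\otimes^{\LL}k=R\Gamma(X^{\ad},\Omega^i_+/\fm)$ lies in degrees $[0,d]$. The finite $k$-algebra $H^0(X^{\ad},\mO^+/\fm)$ is reduced. It has no nontrivial idempotents, because $X^{\ad}$ is connected. So it equals $k$. By Theorem \ref{thm:hodge}(3), the trace identifies $H^d(\Hdg^d(X))$ with $\mO_C$.

By (1), $P$ has Tor amplitude in $[0,2d]$, and $H^{2d}(P)/\xi\cong\mO_C$. So $H^{2d}(P)$ is cyclic. By (4), it becomes free of rank one over $W(C^\flat)\supset\Ainf$. Hence it is free of rank one.

Modulo $\xi$, the pairing $P\otimes^{\LL}P\to H^{2d}(P)[-2d]$ respects the filtration in (1). On graded pieces it gives the pairings of Theorem \ref{thm:hodge}(3). So it is perfect.
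\end{proof}

\subsection{Breuil--Kisin--Fargues modules}

\begin{proof}[Proof of Theorem \ref{thm:main}(7)]
In view of (3), we must show that each $H^i(P)$ is finitely presented and becomes free after inverting $p$. By \cite[Corollaries 4.12 and 4.17]{BMS}, it suffices to show that all the $H^i(P)[1/p]$ are finite projective.

By \cite[Theorem 6.5]{dJ}, there is an alteration $g\colon Y\to X$ such that $Y$ has a proper strictly semistable model defined over a discrete valuation ring. By (5) and \cite[Theorem 8.2]{KY}, the modules $H^i_\Prism(Y)[1/p]$ are finite free. So it suffices to show that $g^*[1/p]$ is split injective.

The cofiber of $\Fil^d_N\to\phi^*\Prism_X$ has no cohomology in degree $2d$. So \eqref{eq:nygaard} shows that Frobenius sends a generator of $H^{2d}_\Prism(X)$ to $\xi^d$ times a generator. The same holds for $Y$.

In terms of generators, $g^*$ on $H^{2d}_\Prism$ is therefore multiplication by an element $c$ such that $\phi(c)$ is a unit multiple of $c$. By (4), $c\ne0$. Write $c=p^mc'$, where $c'$ has nonzero image $\bar c'$ in $\mO_C^\flat$. Then $|\bar c'|^p=|\bar c'|$, so $c'$ is a unit. Let $g_*$ be the adjoint of $g^*$ under Poincar\'e duality. Then $g_*g^*=c$, which is invertible after inverting $p$.
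\end{proof}

\subsection{Torsion}
The inequality between \'etale and de Rham Betti numbers, proved in \cite{BMS,CK,KY} in the presence of a model, now extends to arbitrary reduction.

\begin{corollary}
Let $X$ be as in Theorem \ref{thm:main}. For every $i$,
\[
\dim_{\F_p}H^i_{\et}(X,\F_p)\le\dim_kH^i(R\Gamma^+_{\mathrm{dR}}(X)\otimes^{\LL}k)\le\sum_j\dim_kH^{i-j}(\Hdg^j(X)\otimes^{\LL}k)<\infty.
\]
In particular, if $R\Gamma^+_{\mathrm{dR}}(X)$ has torsion-free cohomology, then so does $R\Gamma_{\et}(X,\Z_p)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}(4) and (2), the first two numbers are the $i$-th Betti numbers of the generic and special fibers of the perfect $\mO_C^\flat$-complex $P/p$. So the first inequality is semicontinuity. The second comes from the Hodge filtration.

If $R\Gamma^+_{\mathrm{dR}}(X)$ has torsion-free cohomology, then the middle number is the $i$-th Betti number of $X$. The universal coefficient formula then excludes torsion in \'etale cohomology.
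\end{proof}

\end{document}
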